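\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title[Torsion in genus one]{Torsion in the cohomology of genus one moduli spaces and Kuga--Sato varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

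\begin{document}

\begin{abstract}
We prove that the torsion in the integral cohomology of the stack $\Mbar_{1,n}$ has exponent exactly $24$ for every $n$, and we give a generating function for its $3$-primary part. The proof rests on a theorem about elliptic surfaces: the desingularized fiber powers of a non-isotrivial semistable elliptic surface with a section have torsion-free integral cohomology. This applies to the Kuga--Sato varieties of all weights.
\end{abstract}

\maketitle

\section{Introduction}
For $n\geq 1$, let $\Mbar_{1,n}$ be the moduli stack of stable $n$-pointed complex curves of genus one. More generally, for a vector $\calA\in((0,1]\cap\Q)^n$, let $\Mbar_{1,\calA}$ be Hassett's stack of $\calA$-stable curves \cite{Hassett}. This paper is about the torsion in the integral cohomology of these stacks. The cohomology of a stack always means that of its homotopy type, and not that of its coarse space. For instance, $\Mbar_{1,1}$ is the weighted projective line with weights $4$ and $6$, so
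\begin{equation}\label{M11}
H^*(\Mbar_{1,1};\Z)=\Z[\lambda]/(24\lambda^2),
\end{equation}
where $\lambda$ is the Hodge class. Our first theorem says that adding marked points never creates torsion of any new order.

\begin{mainthm}\label{Exponent}
For every $n\geq1$, the torsion subgroup of $H^*(\Mbar_{1,n};\Z)$ has exponent exactly $24$. The same holds for every $\Mbar_{1,\calA}$.
\end{mainthm}

All automorphism groups here have order dividing $12$, so the cohomology of the coarse spaces also has no $p$-torsion for $p\geq5$.

We deduce Theorem \ref{Exponent} from a statement about varieties. Let $\calE\to C$ be a relatively minimal elliptic surface with a section, over a smooth connected projective complex curve. We assume throughout that there is at least one singular fiber, and that each singular fiber has type $I_m$ for some $m\geq1$. The $k$-fold fiber power $\calE^k$ over $C$ has toric singularities. By a \emph{toroidal resolution} of $\calE^k$ we mean a resolution obtained by subdividing the associated fans, as in Section \ref{FiberPowers}. The main examples are the Kuga--Sato varieties, which are Deligne's resolutions \cite{Deligne,Scholl} for the universal curve over $X(N)$, $N\geq3$, or over $X_1(N)$, $N\geq5$.

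\begin{mainthm}\label{TorsionFree}
For every $k\geq0$, every toroidal resolution of $\calE^k$ has torsion-free integral cohomology. In particular, this holds for all of the above Kuga--Sato varieties.
\end{mainthm}

We can also count the $3$-torsion of $\Mbar_{1,n}$. For $r\geq2$, let $p_r(s)$ be the Poincar\'e polynomial of $\Mbar_{0,r+1}$. Put $p_1=1$ and
\[\Phi:=1+\sum_{r\geq1}p_r(s)\frac{x^r}{r!}.\]
By Theorem \ref{Exponent}, the $3$-primary torsion of $H^i(\Mbar_{1,n};\Z)$ is $(\Z/3)^{t_{n,i}}$ for some $t_{n,i}\geq0$.

\begin{mainthm}\label{ThreeTorsion}
We have
\[\sum_{n,i}t_{n,i}\,s^i\frac{x^n}{n!}=\frac{s^4}{2(1-s^2)}\left(\frac{\Phi^{1+s+s^2}-1}{1+s+s^2}+\frac{\Phi^{1-s+s^2}-1}{1-s+s^2}\right).\]
\end{mainthm}

The Betti numbers of $\Mbar_{1,n}$ were found by Getzler \cite{Getzler}, so Theorems \ref{Exponent} and \ref{ThreeTorsion} determine the groups $H^i(\Mbar_{1,n};\Z[1/2])$ for all $i$ and $n$. Sample values are given in Table \ref{Table}. For the $2$-primary torsion we determine the exponent, but not the isomorphism type.

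\subsection{Context}
Keel proved that $\Mbar_{0,n}$ has torsion-free cohomology \cite{Keel}. In genus one, the cohomology involves that of $\SL_2(\Z)$ with coefficients in tensor powers of $\Z^2$, and such group cohomology has torsion at every prime. For example, Dickson's polynomial $x^py-xy^p$ is invariant modulo $p$ and does not lift to an integral invariant, so $H^1(\SL_2(\Z);\mathrm{Sym}^{p+1}\Z^2)$ has $p$-torsion. One might therefore expect larger and larger torsion primes as $n$ grows. They do not appear, because the singular fibers impose a strong condition. An invariant of the monodromy modulo $p$ extends across them only if it is an invariant of the algebraic group $\SL_2$, and all such invariants lift.

\subsection{Related work}
The rational cohomology of $\Mbar_{1,n}$ is well understood through the work of Getzler \cite{Getzler} and Petersen \cite{Petersen}. The integral results known to us concern small $n$. The integral Chow ring was computed by Edidin--Graham for $n=1$ \cite{EG}, by Di Lorenzo--Pernice--Vistoli and Inchiostro for $n=2$ \cite{DLPV,Inchiostro}, by Bishop for $n=3$ \cite{Bishop}, and by Battistella--Di Lorenzo for $n\leq6$ \cite{BDL1,BDL2}. Cusp forms first contribute to the cohomology when $n=11$, beyond the range of these computations.

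For $k=1$, Theorem \ref{TorsionFree} is classical; see Cox--Zucker \cite{CZ}. Torsion in the case $k=2$, where the two factors may also be different, was studied by Schoen \cite{Schoen}. For Kuga--Sato varieties, Nekov\'a\v{r} \cite[\S2]{Nekovar} treats the summand cut out by Scholl's projector, at primes $p>k$ subject to further conditions in terms of the level. Theorem \ref{TorsionFree} covers the whole cohomology at all primes.

We pass from fiber powers to $\Mbar_{1,n}$ through the Hassett space in which all markings are light. Kannan--Serpente--Yun \cite{KSY} showed that the Hodge--Deligne polynomials of these two families of moduli spaces differ by a change of variables, and Kiem derives its numerical form from a sequence of blow-ups \cite[\S3]{Kiem}. Proposition \ref{Change} is the version of their formula with integer coefficients. The reduced groups of Section \ref{Reduced} are cross-effects in the sense of Eilenberg--Mac Lane \cite{EM}. They take the place of Scholl's projector and have no denominators.

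\subsection{Outline of the paper}
Section \ref{Background} collects the facts we need on Hassett spaces and on fiber powers. Section \ref{Reduced} introduces reduced cohomology and computes it near a singular fiber. Theorems \ref{Exponent} and \ref{TorsionFree} are proved in Section \ref{MainProof}. Section \ref{Calculations} contains the proof of Theorem \ref{ThreeTorsion}, a table, and two questions.

\section{Background}\label{Background}

\subsection{Hassett spaces}\label{HassettSpaces}
Let $\calA=(a_1,\dots,a_n)$. The stack $\Mbar_{1,\calA}$ classifies nodal curves of genus one with smooth marked points $p_i$, such that $K+\sum a_ip_i$ is ample and coinciding markings have total weight at most $1$. It is smooth and proper of dimension $n$, and it depends only on which sets of markings have weight greater than $1$. Lowering the weights gives a birational \emph{reduction morphism} \cite[Theorem 4.1]{Hassett}. Suppose that exactly one set $I$ passes from weight $>1$ to weight $\leq1$. Then the reduction morphism is the blow-up of the locus where the markings in $I$ coincide, and this locus is a Hassett space with $n-|I|+1$ markings \cite[\S3.1]{BM}.

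We write $\calX_k$ for the Hassett space with $k+1$ markings $p_0,\dots,p_k$ of total weight at most $1$. Its curves are smooth, or are cycles of rational curves with a marking on every component, and the markings may coincide freely. We have $\calX_0=\Mbar_{1,1}$, and $\calX_{k+1}\to\calX_k$ is the universal curve \cite[Proposition 5.4]{Hassett}. For $S\subset[k]=\{1,\dots,k\}$ there are morphisms
\[\pi_S:\calX_k\to\calX_{|S|},\qquad\sigma_S:\calX_{|S|}\to\calX_k,\qquad\pi_S\sigma_S=\mathrm{id}.\]
The first forgets the markings in $[k]\smallsetminus S$, and the second places them at $p_0$.

\subsection{Fiber powers}\label{FiberPowers}
Near a fiber of type $I_m$, there is a coordinate $t$ on $C$ in which $\calE$ is the Tate family $\C^*/t^{m\Z}$. We recall the standard toric description of its fiber powers; see \cite{Mumford}.

Cut $\R^k$ into unit cubes, and take the fan of cones over these cubes in $\R^k\times\{1\}\subset\R^{k+1}$. It defines a toric variety, locally of finite type, with torus coordinates $(z_1,\dots,z_k,t)$. The group $L=m\Z^k$ acts by translation on $\R^k$, and by $z_i\mapsto t^{\ell_i}z_i$ on the variety. The action is free and properly discontinuous on $\{|t|<1\}$, and for small $|t|$ the quotient is $\calE^k$. A \emph{toroidal resolution} is given by choosing, for each singular fiber, a smooth $L$-invariant subdivision of this fan with finitely many orbits of cones.

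We use one resolution in particular. Put $x_0=0$, and let $\Delta_k$ be the triangulation of $\R^k$ cut out by the hyperplanes
\[x_i-x_j\in\Z,\qquad0\leq i<j\leq k.\]
Its simplices are the chains $v_0<v_1<\dots<v_r\leq v_0+(1,\dots,1)$ in $\Z^k$, and they are unimodular. Let $Y_k$ be the corresponding smooth toric variety, and let $W_k$ be the resulting resolution of $\calE^k$. It is a compact complex manifold of dimension $k+1$, with $W_0=C$ and $W_1=\calE$.

We write $C^\circ\subset C$ for the locus of smooth fibers and $W_k^\circ$ for its preimage. A simplex $\tau$ with $|\tau|\geq1$ vertices gives a torus orbit $O_\tau\subset Y_k$ of codimension $|\tau|$. The fiber of $W_k$ over $t=0$ is the disjoint union of the $O_\tau$, with $\tau$ taken modulo $L$.

The coordinate projections $\R^k\to\R^S$ and inclusions $\R^S\to\R^k$ are simplicial. They therefore induce morphisms $\pi_S:W_k\to W_{|S|}$ and $\sigma_S:W_{|S|}\to W_k$, which extend the projections and zero sections of $W_k^\circ$. Each of them sends an orbit of codimension $r$ into an orbit of codimension at most $r$.

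\begin{lem}\label{Modular}
If all singular fibers have type $I_1$, then $W_k\cong C\times_{\calX_0}\calX_k$, compatibly with the maps $\pi_S$ and $\sigma_S$. The same holds for the Tate family with $m=1$ over a disc.
\end{lem}
\begin{proof}
Each maximal simplex of $\Delta_{k+1}$ projects onto one of $\Delta_k$, with exactly two vertices identified. So $W_{k+1}\to W_k$ has the form $(y,y',y_1,\dots,y_k)\mapsto(yy',y_1,\dots,y_k)$ in toric charts, and it is a flat family of nodal curves. The simplicial maps $x\mapsto(x,x_j)$, for $0\leq j\leq k$, give $k+1$ sections. They avoid the nodes because the total space is smooth.

The fiber over a point of $O_\tau$ is a cycle of rational curves. Its components correspond to the simplices that project bijectively onto $\tau$, modulo translation in the last coordinate. Each such simplex has a translate in a hyperplane $x_{k+1}=x_j$, so each component carries a section. We obtain a classifying map $W_k\to C\times_{\calX_0}\calX_k$.

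This map is an isomorphism for $k=0$. If it is one for $k$, then passing to universal curves gives an isomorphism for $k+1$. That isomorphism agrees with the classifying map over $C^\circ$, and hence everywhere. Compatibility with $\pi_S$ and $\sigma_S$ can also be checked over $C^\circ$.
\end{proof}

A general pencil of plane cubics has twelve fibers of type $I_1$. The class $\lambda$ has degree $1$ on its base and degree $1/24$ on $\calX_0$. For this surface, Lemma \ref{Modular} therefore gives a finite flat morphism
\begin{equation}\label{Cover}
g:W_k\to\calX_k,\qquad\deg g=24.
\end{equation}

\section{Reduced cohomology}\label{Reduced}
For $j\in[k]$, let $\epsilon_j=\sigma_{[k]\smallsetminus j}\,\pi_{[k]\smallsetminus j}$ be the map that moves the $j$th point to the origin. The $\epsilon_j$ are commuting idempotent endomorphisms of $W_k$, and likewise of $\calX_k$.

Let $(h_k)_{k\geq0}$ be a sequence of abelian groups on which the maps $\pi_S$ and $\sigma_S$ act contravariantly, such as $h_k=H^i(W_k;\Z)$. We define the \emph{reduced part} $\widetilde h_k\subset h_k$ as the image of the projector
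\[\Pi:=\prod_{j=1}^k(1-\epsilon_j^*).\]
A tilde will always have this meaning. Taking reduced parts preserves exact sequences. The image of $\prod_{j\notin S}\epsilon_j^*=\pi_S^*\sigma_S^*$ is a copy of $h_{|S|}$, so the joint eigenspace decomposition for the $\epsilon_j^*$ reads
\begin{equation}\label{Decomposition}
h_k\cong\bigoplus_{S\subset[k]}\widetilde h_{|S|}.
\end{equation}

Fix a prime $p$, put $\F=\F_p$, and let $E$ be a smooth fiber of $\calE$.

\begin{lem}\label{Open}
We have $\Ht^i(W_k^\circ;\F)=0$ for $i<k$. Restriction to a fiber embeds $\Ht^k(W_k^\circ;\F)$ in $\Ht^k(E^k;\F)=H^1(E;\F)^{\otimes k}$.
\end{lem}
\begin{proof}
The $\epsilon_j$ act on the Leray spectral sequence of $W_k^\circ\to C^\circ$. The reduced part of $H^*(E^k)$ is $(H^1(E)\oplus H^2(E))^{\otimes k}$, which begins in degree $k$.
\end{proof}

To treat the singular fibers, we need an exactness property of Ishida's complex for the fan of $Y_k$. Let $M$ be the character lattice of the torus of $Y_k$, tensored with $\F$. For a simplex $\tau$ of $\Delta_k$, possibly empty, let $\tau^\perp\subset M$ be the annihilator of the vectors $(v,1)$ with $v$ a vertex of $\tau$. Write $\iota_v$ for contraction with $(v,1)$. Fix $b\geq1$ and set
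\[I^r:=\prod_{|\tau|=r}\ext^{b-r}\tau^\perp,\qquad0\leq r\leq b.\]
This is a complex, whose differential has the component $\iota_v$ from $\tau$ to $\tau\cup\{v\}$.

\begin{lem}\label{Ishida}
We have $H^r(I^\bullet)=0$ for $r<b$.
\end{lem}
\begin{proof}
Let $K\subset\Delta_k$ be the triangulation of a cube $[-c,c]^k$. Let $I_K^\bullet$ be the quotient complex formed by the factors with $\tau\in K$. Then $I^\bullet$ is the inverse limit of the finite-dimensional complexes $I_K^\bullet$, so it suffices to prove the claim for these.

Let $\F[K]$ be the face ring of $K$, with variables $X_v$. Since $K$ is a ball, $\F[K]$ is Cohen--Macaulay of dimension $k+1$, by Reisner's theorem \cite[Chapter II]{Stanley}. Send $u\in M$ to $\sum_v\langle u,(v,1)\rangle X_v$. Since the simplices are unimodular, a basis of $M$ goes to a system of parameters, and hence to a regular sequence. So the Koszul complex with terms $\F[K]_r\otimes\ext^{b-r}M$ and differential $\sum_vX_v\otimes\iota_v$ is exact for $r<b$.

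The complex $I_K^\bullet$ embeds in this one by $\omega\mapsto X_\tau\otimes\omega$, where $X_\tau=\prod_{v\in\tau}X_v$. Filter both by the number of distinct variables in a monomial. The graded piece of the Koszul complex indexed by $\tau$ is the total degree $b$ part of
\[X_\tau\,\F[X_v:v\in\tau]\otimes\ext^\bullet M,\]
with differential $\sum_{v\in\tau}X_v\otimes\iota_v$. The vectors $(v,1)$ for $v\in\tau$ are linearly independent over $\F$, so the cohomology of this piece is $X_\tau\otimes\ext^{b-|\tau|}\tau^\perp$. The embedding is therefore a quasi-isomorphism.
\end{proof}

\begin{prop}\label{Supports}
For $i\leq k$, every element of $\Ht^i(W_k,W_k^\circ;\F)$ is a linear combination of classes of orbit closures. In particular, it is the reduction of an integral class.
\end{prop}
\begin{proof}
By excision, we may work near one singular fiber, of type $I_m$. Let $U_r$ be the open set formed by the smooth fibers and the orbits of codimension at most $r$. The Thom isomorphism and the identity $H^j(O_\tau;\F)=\ext^j\tau^\perp$ give a spectral sequence
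\[E_1^{r,b}=H^{r+b}(U_r,U_{r-1})=\bigoplus_{\substack{\tau\bmod L\\|\tau|=r}}\ext^{b-r}\tau^\perp\ \Longrightarrow\ H^{r+b}(U_{k+1},U_0),\qquad1\leq r\leq b.\]
The maps $\pi_S$ and $\sigma_S$ preserve the filtrations, so they act on this spectral sequence.

The differential $d_1:E_1^{r,b}\to E_1^{r+1,b}$ is the residue map. On the cover $Y_k$, the residue from $O_\tau$ to $O_{\tau\cup\{v\}}$ is $\iota_v$. Hence $E_1^{\bullet,b}$ is the complex of $L$-invariants of $I^1\to\dots\to I^b$. The group $L$ acts freely on nonempty simplices, so $I^r$ is a coinduced module for $r\geq1$ and has no higher group cohomology. Since $I^0=\ext^bM$, Lemma \ref{Ishida} gives
\begin{equation}\label{E2}
E_2^{r,b}\cong H^{r-1}(L;\ext^bM)\qquad\text{for }1\leq r<b.
\end{equation}

We now study how the dimension of \eqref{E2} depends on $k$. Let $u_1,\dots,u_k,u_0$ be the basis of $M$ given by $z_1,\dots,z_k,t$. The $i$th generator of $L$ acts on $\ext^\bullet M$ as $1+N_i$, where $N_i=\pm m\,u_0\wedge\partial/\partial u_i$. So $H^\bullet(L;\ext^bM)$ is computed by the Koszul complex
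\[\ext^\bullet\langle\eta_1,\dots,\eta_k\rangle\otimes\ext^bM,\qquad d=\sum_i\eta_i\otimes N_i.\]
Define the support of a monomial to be the set of $i\in[k]$ such that $\eta_i$ or $u_i$ occurs in it. The differential preserves supports, and the summand with support $S$ depends only on $|S|$, up to isomorphism. In cohomological degree $r-1$, this summand is zero when $|S|\geq r+b$. Thus, for fixed $r<b$, there are integers $c_j$ such that
\[\dim E_2^{r,b}=\sum_j\binom kjc_j\quad\text{for all }k\geq0,\qquad c_j=0\text{ for }j\geq r+b.\]

Comparing with \eqref{Decomposition} and using binomial inversion, we find that $\dim\widetilde E_2^{r,b}=c_k$. This vanishes when $r+b\leq k$. So in total degree $i\leq k$, only a term with $r=b$ can have a nonzero reduced part. If $i$ is odd, there is no such term. If $i=2b$, then $E_\infty^{b,b}$ is the smallest step of the filtration. It is the image of $H^{2b}(U_{k+1},U_{b-1})$, which is spanned by the classes of the orbit closures of codimension $b$.
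\end{proof}

\section{Proofs of Theorems \ref{Exponent} and \ref{TorsionFree}}\label{MainProof}
By Lemma \ref{Open} and Proposition \ref{Supports}, the one thing left to understand in degrees at most $k$ is the restriction of $H^k(W_k;\F)$ to a smooth fiber. A class $y\in H^k(W_k;\F)$ defines a multilinear form on $H_1(E;\F)$ by
\[\phi_y(\gamma_1,\dots,\gamma_k):=\langle y,\gamma_1\times\dots\times\gamma_k\rangle.\]
A \emph{vanishing cycle} is a class in $H_1(E;\Z)$ obtained by taking a circle $|z|=\text{const}$, with either orientation, in a Tate curve near a singular fiber and transporting it along a path in $C^\circ$.

\begin{lem}\label{Tori}
Let $\alpha$ be a vanishing cycle. Then $\phi_y$ vanishes whenever more than half of its arguments are equal to $\alpha$.
\end{lem}
\begin{proof}
Parallel transport does not change homology classes in $W_k$. We may therefore take $E=\C^*/t_0^{m\Z}$, with $t_0>0$ small and $\alpha$ the class of a circle $|z|=\text{const}$. Let $\beta$ be the class of $\R_{>0}/t_0^{m\Z}$. By multilinearity and symmetry, it suffices to show that $\beta^{\times a}\times\alpha^{\times b}$ is zero in $H_k(W_k;\Z)$ when $a+b=k$ and $b>a$.

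Choose distinct rational numbers $c_{a+1},\dots,c_k$ in $(0,1)$. In the positive real points of $Y_k$, consider
\[A:=\{(z,t):0<t\leq t_0,\quad t^m\leq z_i\leq1\text{ for }i\leq a,\quad z_j=t^{c_j}\text{ for }j>a\}.\]
This is a relatively compact semialgebraic set of dimension $a+1$. Hence $A_0:=\overline A\smallsetminus A$, which lies over $t=0$, has dimension at most $a$. Let $G=(S^1)^b$ act by rotating $z_{a+1},\dots,z_k$. We claim that each $w\in A_0$ is fixed by one of the circle factors of $G$.

Suppose that $w\in O_\tau$, and take a sequence in $A$ converging to $w$. Use the chart of a maximal simplex containing $\tau$. It has coordinates $y_v$ with $t=\prod_v y_v$ and $z_i=\prod_v y_v^{v_i}$, so that
\[\left(\frac{\log z_i}{\log t}\right)_{1\leq i\leq k}=\sum_v\frac{\log y_v}{\log t}\,v.\]
The coefficients on the right sum to $1$. Along our sequence they tend to $0$ for $v\notin\tau$, and they are eventually positive for $v\in\tau$. So the left side accumulates at a point
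\[x=(x_1,\dots,x_a,c_{a+1},\dots,c_k)\]
of the closed simplex $\tau$. Since $b>a$, some $c_j$ is congruent modulo $\Z$ to none of $x_1,\dots,x_a$. Then $x$ lies on no hyperplane of $\Delta_k$ involving the index $j$, so $\tau$ contains a segment parallel to the $j$th axis. The $j$th circle therefore acts trivially on $O_\tau$, which proves the claim.

It follows that $\dim(G\cdot A_0)\leq a+b-1<k$. The image of $G\cdot\overline A$ in $W_k$ is a compact subanalytic set. It consists of a cylinder $T\times(0,t_0]$, where $T$ is a torus representing $\beta^{\times a}\times\alpha^{\times b}$, together with a set of dimension less than $k$. Triangulating it gives a $(k+1)$-chain whose boundary is $T\times\{t_0\}$.
\end{proof}

\begin{lem}\label{Cusps}
Every primitive class in $H_1(E;\Z)$ is a vanishing cycle.
\end{lem}
\begin{proof}
Let $\Gamma\subset\SL_2(\Z)$ be the monodromy group. The $j$-invariant factors as $C^\circ\to\Gamma\backslash\mathbb H\to\C$. It has a pole at each point of the nonempty set $C\smallsetminus C^\circ$, so it is proper and nonconstant. The first map is then proper and open, and hence surjective. Thus $\Gamma$ has finite index, and over each cusp of $\Gamma$ lies a point of $C\smallsetminus C^\circ$. The cusps are the $\Gamma$-orbits of primitive vectors up to sign, and a singular fiber lies over the orbit formed by its vanishing cycles.
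\end{proof}

\begin{lem}\label{Invariants}
Let $e,f$ be a basis of $\F^2$, and let $\phi$ be a $k$-linear form on $\F^2$. Suppose that for each $\alpha\in\{e,f,e+f\}$, the form $\phi$ vanishes whenever more than half of its arguments are equal to $\alpha$. Then $\phi$ is a linear combination of the forms $\prod\det(\gamma_i,\gamma_j)$, where each product runs over a perfect matching of $[k]$.
\end{lem}
\begin{proof}
Write $\gamma_i=x_ie+y_if$. The conditions for $e$ and $f$ say that each monomial of $\phi$ has exactly $k/2$ factors $y_i$. In particular, $\phi=0$ if $k$ is odd. Otherwise, set all $x_i=1$ to obtain a homogeneous polynomial $P(y)$ of degree $k/2$.

The condition for $e+f$ says that $P(y_1+1,\dots,y_k+1)$ has no terms of degree less than $k/2$, so it equals $P(y)$. By homogeneity, $P(y_1+c,\dots,y_k+c)=P(y)$ for every $c\in\overline\F$. Thus $\phi$ is invariant under $y_i\mapsto y_i+cx_i$, and by symmetry also under $x_i\mapsto x_i+cy_i$. These transformations generate $\SL_2(\overline\F)$. The first fundamental theorem of invariant theory, which holds in every characteristic \cite{DCP}, states that the invariants of $\SL_2(\overline\F)$ on tuples of vectors are generated by the determinants $\det(\gamma_i,\gamma_j)$. The lemma is its multilinear part.
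\end{proof}

\begin{prop}\label{Lifting}
Let $W=W_k$ with $p$ any prime, or let $W=\calX_k$ with $p$ odd. Then $\Ht^i(W;\Z_{(p)})$ is torsion-free for $i\leq k+1$.
\end{prop}
\begin{proof}
By the Bockstein sequence, it suffices to show that each $y\in\Ht^i(W;\F)$ with $i\leq k$ lifts to $H^i(W;\Z_{(p)})$, since $\Pi$ turns any lift into a reduced one. We may assume $k\geq1$.

First let $W=W_k$, and suppose that $i=k$. By Lemmas \ref{Tori}, \ref{Cusps} and \ref{Invariants}, the form $\phi_y$ is a linear combination of products of determinants. Let $D_{ab}\subset W_k$ be the closure of the divisor in $W_k^\circ$ where the $a$th and $b$th points agree. For a perfect matching of $[k]$, the integral class $\Pi(\prod[D_{ab}])$ restricts on $E^k$ to the corresponding product of determinants, up to sign. After subtracting a combination of these classes from $y$, we may assume that $\phi_y=0$.

Now Lemma \ref{Open} shows that $y$ restricts to zero on $W_k^\circ$, and the same is automatically true when $i<k$. So $y$ comes from $\Ht^i(W_k,W_k^\circ;\F)$, and it lifts by Proposition \ref{Supports}.

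The same argument applies to $\calX_k$. Lemma \ref{Open} holds for the locus of smooth curves, with the same proof. The form $\phi_y$ can be computed after pulling back along \eqref{Cover}, and the divisors $D_{ab}$ are defined on $\calX_k$. Finally, by Lemma \ref{Modular}, a neighborhood of the singular fiber of $\calX_k\to\calX_0$ is the quotient of the local model with $m=1$ by a group of order $2$ that commutes with the $\epsilon_j$. As $p$ is odd, the lifting statement of Proposition \ref{Supports} passes to the quotient by averaging.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TorsionFree}]
We first treat $W_k$, by induction on $k$. In the decomposition \eqref{Decomposition} of $H^i(W_k;\Z)$, the summands with $S\neq[k]$ are torsion-free by induction. By Proposition \ref{Lifting}, it follows that $H^i(W_k;\Z)$ is torsion-free for $i\leq k+1$. Since $W_k$ is a closed oriented manifold of real dimension $2k+2$, the torsion of $H^i$ is isomorphic to that of $H^{2k+3-i}$. This covers the degrees $i\geq k+2$.

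It remains to compare different resolutions. A smooth complete toric variety has torsion-free cohomology \cite[Theorem 10.8]{Danilov}. Hence blowing up such a subvariety of a complex manifold does not change the torsion.

Given a toroidal resolution, pass to the barycentric subdivision of its fans. This blows up the orbit closures in order of increasing dimension. At each stage the centers in the toric cover are disjoint and are permuted freely by $L$, so their images are smooth complete toric varieties. The result is a toroidal embedding without self-intersection, whose boundary is the union of the singular fibers. Any two resolutions of this kind have a common smooth subdivision.

Toroidal weak factorization \cite[\S8]{AMR} states that a proper birational toroidal morphism of smooth toroidal embeddings without self-intersection factors into blow-ups and blow-downs along smooth closed strata. Here each center is smooth and is normalized by an orbit closure in the toric cover, so it is again a smooth complete toric variety. Thus all toroidal resolutions have the same torsion as $W_k$.
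\end{proof}

We now return to heavy markings. For a set partition $P$ of the $n$ markings, let $\Delta_P\subset\calX_{n-1}$ be the locus where the markings in each block coincide. Then $\Delta_P\cong\calX_{|P|-1}$. Define polynomials $\mu_r(s)$ by $\log\Phi=\sum_{r\geq1}\mu_r(s)x^r/r!$.

\begin{prop}\label{Change}
Let $\calA$ have length $n$, and let $\rho:\Mbar_{1,\calA}\to\calX_{n-1}$ be the reduction morphism. There are integers $m_{P,j}\geq0$ such that
\[R\rho_*\Z\cong\bigoplus_{P,j}\Z_{\Delta_P}[-2j]^{\oplus m_{P,j}}.\]
For $\Mbar_{1,n}$, they are given by $\sum_jm_{P,j}s^{2j}=\prod_{B\in P}\mu_{|B|}(s)$.
\end{prop}
\begin{proof}
Lower the weights along a general path. By Section \ref{HassettSpaces}, this factors $\rho$ into blow-ups. Each center is a Hassett space with fewer markings, and it maps onto some $\Delta_P$ by its own reduction morphism. For the blow-up of a smooth center $Z$ of codimension $c$, the derived pushforward of $\Z$ is $\Z\oplus\bigoplus_{0<j<c}\Z_Z[-2j]$. The first claim follows by induction on $n$.

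For $\Mbar_{1,n}$, take a point of $\calX_{n-1}$ whose markings coincide exactly according to a partition $Q$. The fiber of $\rho$ over it is the product of the spaces $\Mbar_{0,|B|+1}$ over the blocks $B\in Q$ with $|B|\geq2$. Taking stalks gives
\[\sum_{P\text{ refines }Q}\ \sum_jm_{P,j}s^{2j}=\prod_{B\in Q}p_{|B|}(s).\]
This triangular system has a unique solution, and the stated one satisfies it by the exponential formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Exponent}]
Let $y\in H^*(\calX_k;\Z)$ be a torsion class, and let $g$ be the cover \eqref{Cover}. By Theorem \ref{TorsionFree} we have $g^*y=0$, so $24y=g_*g^*y=0$. By Proposition \ref{Change}, the group $H^*(\Mbar_{1,\calA};\Z)$ is a direct sum of shifted copies of the groups $H^*(\calX_k;\Z)$. Its torsion is therefore killed by $24$.

Since $\rho$ is birational, one of these summands is $H^*(\calX_{n-1};\Z)$. By \eqref{Decomposition}, this contains $H^*(\calX_0;\Z)$, in which $\lambda^2$ has order $24$ by \eqref{M11}.
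\end{proof}

\section{Calculations}\label{Calculations}

\subsection{The $3$-torsion}
In this subsection, homology and cohomology have coefficients in $\Z_{(3)}$. By Theorem \ref{Exponent}, the torsion of $H^j(\calX_k)$ is an $\F_3$-vector space. Let $\theta_j$ be its dimension.

Consider the monomials $\xi_1^{e_1}\cdots\xi_k^{e_k}$ with $0\leq e_i\leq2$ and with even total degree. They form a basis of the space $V$ of even functions $\F_3^k\to\F_3$. For even $j$, let $a_j$ be the number of these monomials of degree at most $j-4$. For odd $j$, put $a_j=0$.

\begin{prop}\label{Light}
We have $\theta_j=a_j$ for all $j$. Equivalently,
\[\sum_j\theta_js^j=\frac{s^4}{1-s^2}\cdot\frac{(1+s+s^2)^k+(1-s+s^2)^k}{2}.\]
\end{prop}
\begin{proof}
We use induction on $k$. The case $k=0$ is \eqref{M11}, so let $k\geq1$ and put $d=k+1$.

The singular curves in $\calX_k$ have at most two automorphisms. So an automorphism of order $3$ occurs only on the elliptic curve $E$ with $j$-invariant $0$, with all markings in the fixed subgroup $E^{\mu_3}\cong\F_3$. These points form a finite substack $\Sigma=[\F_3^k/\mu_6]$. Its odd cohomology vanishes, and $H^i(\Sigma)=V\cdot\lambda^{i/2}$ for even $i>0$. For such $i$, restriction gives a map $r_i:H^i(\calX_k)\to V$.

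We claim that the image of $r_i$ is spanned by the basis monomials of degree at most $i$. Put $\xi_0=0$. The divisor $\{p_a=p_b\}$ has the tangent line at $p_a$ as its normal bundle, so its class restricts to $(\xi_a-\xi_b)^2-1$. Also $\lambda$ restricts to $1$. These functions span the even polynomials of degree at most $2$, and taking products gives one inclusion.

For the other inclusion, note that $r_i$ factors through $H^i([E^k/\mu_3])$. A translation $T$ by an element of $\F_3^k$ commutes with $\mu_3$ and acts trivially on $H^*(E^k)$. So $T^*-1$ raises the Leray filtration for $[E^k/\mu_3]\to B\mu_3$, and any product of $i+1$ such operators kills $H^i$. All $(i+1)$-fold finite differences of a function in the image of $r_i$ therefore vanish, so the function has degree at most $i$. This proves the claim. The involution $e_a\mapsto2-e_a$ on exponents now gives
\[\dim\operatorname{coker}r_i=a_{2d-i}.\]

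The stabilizers on $\calX_k\smallsetminus\Sigma$ are $2$-groups, so this stack satisfies Poincar\'e duality over $\Z_{(3)}$. Since $\Sigma$ has real codimension $2d$, we get
\[H^i(\calX_k,\Sigma)\cong H_{2d-i}(\calX_k\smallsetminus\Sigma)\cong H_{2d-i}(\calX_k)\qquad\text{for }i\geq2.\]
For even $i\geq2$, the exact sequence of the pair becomes
\begin{equation}\label{Pair}
0\to H_{2d-i}(\calX_k)\to H^i(\calX_k)\xrightarrow{r_i}V\to H_{2d-i-1}(\calX_k)\to H^{i+1}(\calX_k)\to0.
\end{equation}
The torsion of $H_{2d-i-1}$ is isomorphic to that of $H^{2d-i}$, so
\begin{equation}\label{Count}
\theta_{2d-i}=a_{2d-i}+\theta_{i+1}\qquad\text{for even }i\geq2.
\end{equation}

Suppose first that $j\leq d$. Sort the monomials by the set $S$ of variables that occur in them, and compare with \eqref{Decomposition}. By induction and binomial inversion, each $S\neq[k]$ contributes equally to $\theta_j$ and to $a_j$. The set $S=[k]$ contributes nothing to $\theta_j$, by Proposition \ref{Lifting}, and nothing to $a_j$, as $j-4<k$. So $\theta_j=a_j$.

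For odd $j>d$, equation \eqref{Count} with $i=j-1$ then gives $\theta_j=0$. For even $j$ with $d<j<2d$, it gives $\theta_j=a_j$ on taking $i=2d-j$. For even $j>2d$, the sequence \eqref{Pair} shows that $\theta_j=\dim V=a_j$.

It remains to treat $j=2d$, where \eqref{Pair} reads $0\to\Z_{(3)}\to H^{2d}\to V\to0$. The subgroup $\Z_{(3)}$ is generated by the class of a general point, which has degree $1$. The pushforward of $\lambda$ along $\sigma_\varnothing$ has degree $1/24$. So the degree map on $H^{2d}$ has image $\frac13\Z_{(3)}$. Its kernel is the torsion subgroup, which therefore maps isomorphically onto a hyperplane in $V$. Hence $\theta_{2d}=\dim V-1=a_{2d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThreeTorsion}]
Let $\Theta_k(s)$ be the series in Proposition \ref{Light}. By Proposition \ref{Change},
\[\sum_{n,i}t_{n,i}\,s^i\frac{x^n}{n!}=\sum_{k\geq0}\Theta_k(s)\frac{(\log\Phi)^{k+1}}{(k+1)!}.\]
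The theorem follows from the identity $\sum_{k\geq0}c^k(\log\Phi)^{k+1}/(k+1)!=(\Phi^c-1)/c$, applied with $c=1\pm s+s^2$.
\end{proof}

\subsection{A table and two questions}
By Theorem \ref{ThreeTorsion}, the $3$-torsion of $\Mbar_{1,n}$ lies in even degrees, and
\[\sum_jt_{n,2j}\,q^j=\frac{q^2}{1-q}\,Q_n(q)\]
for a polynomial $Q_n$. The first six of these polynomials are listed in Table \ref{Table}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|}
\hline
$n$ & \multicolumn{1}{c|}{$Q_n(q)$}\\ \hline
$1$ & $1$\\ \hline
$2$ & $1+q$\\ \hline
$3$ & $1+4q+q^2$\\ \hline
$4$ & $1+11q+11q^2+q^3$\\ \hline
$5$ & $1+26q+70q^2+26q^3+q^4$\\ \hline
$6$ & $1+57q+343q^2+343q^3+57q^4+q^5$\\ \hline
\end{tabular}
\medskip
\caption{Polynomials encoding the $3$-torsion of $H^*(\Mbar_{1,n};\Z)$.}
\label{Table}
\end{table}

The proof of Proposition \ref{Light} does not carry over to the prime $2$, because the locus of curves with an involution meets the singular fiber.

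\begin{quest}
How many summands $\Z/2$, $\Z/4$ and $\Z/8$ does $H^i(\Mbar_{1,n};\Z)$ have?
\end{quest}

Our induction also uses that the base is a curve, since Poincar\'e duality then reduces everything to degrees at most $k+1$.

\begin{quest}
Fix $g\geq2$. Do only finitely many primes occur in the torsion of the groups $H^*(\Mbar_{g,n};\Z)$ as $n$ varies?
\end{quest}

\begin{thebibliography}{DLPV}

\bibitem[AMR]{AMR} D. Abramovich, K. Matsuki, and S. Rashid, \emph{A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension}, Tohoku Math. J. \textbf{51} (1999), 489--537.

\bibitem[BDL1]{BDL1} L. Battistella and A. Di Lorenzo, \emph{Wall-crossing integral Chow rings of $\Mbar_{1,n\leq4}$}, arXiv:2402.14644.

\bibitem[BDL2]{BDL2} L. Battistella and A. Di Lorenzo, \emph{Integral Chow rings of modular compactifications of $\mathcal M_{1,n\leq6}$}, arXiv:2505.04587.

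\bibitem[BM]{BM} A. Bayer and Yu. I. Manin, \emph{Stability conditions, wall-crossing and weighted Gromov--Witten invariants}, Mosc. Math. J. \textbf{9} (2009), 3--32.

\bibitem[Bis]{Bishop} E. Bishop, \emph{The integral Chow ring of $\Mbar_{1,3}$}, arXiv:2402.05020.

\bibitem[CZ]{CZ} D. Cox and S. Zucker, \emph{Intersection numbers of sections of elliptic surfaces}, Invent. Math. \textbf{53} (1979), 1--44.

\bibitem[Dan]{Danilov} V. I. Danilov, \emph{The geometry of toric varieties}, Russian Math. Surveys \textbf{33} (1978), no. 2, 97--154.

\bibitem[DCP]{DCP} C. De Concini and C. Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. \textbf{21} (1976), 330--354.

\bibitem[Del]{Deligne} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki 1968/69, exp. 355.

\bibitem[DLPV]{DLPV} A. Di Lorenzo, M. Pernice, and A. Vistoli, \emph{Stable cuspidal curves and the integral Chow ring of $\Mbar_{2,1}$}, arXiv:2108.03680.

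\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998), 595--634.

\bibitem[EM]{EM} S. Eilenberg and S. Mac Lane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. \textbf{60} (1954), 49--139.

\bibitem[Get]{Getzler} E. Getzler, \emph{The semi-classical approximation for modular operads}, Comm. Math. Phys. \textbf{194} (1998), 481--492.

\bibitem[Has]{Hassett} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. \textbf{173} (2003), 316--352.

\bibitem[Inc]{Inchiostro} G. Inchiostro, \emph{Moduli of genus one curves with two marked points as a weighted blow-up}, Math. Z. \textbf{302} (2022).

\bibitem[KSY]{KSY} S. Kannan, S. Serpente, and C. H. Yun, \emph{Equivariant Hodge polynomials of heavy/light moduli spaces}, arXiv preprint, 2022.

\bibitem[Kee]{Keel} S. Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992), 545--574.

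\bibitem[Kie]{Kiem} Y.-H. Kiem, \emph{Hodge--Deligne polynomials and $S_n$-representations on the cohomology of $\Mbar_{2,n}$}, arXiv:2610.33971.

\bibitem[Mum]{Mumford} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem[Nek]{Nekovar} J. Nekov\'a\v{r}, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. \textbf{107} (1992), 99--125.

\bibitem[Pet]{Petersen} D. Petersen, \emph{The structure of the tautological ring in genus one}, Duke Math. J. \textbf{163} (2014), 777--793.

\bibitem[Sch13]{Schoen} C. Schoen, \emph{Torsion in the cohomology of desingularized fiber products of elliptic surfaces}, Michigan Math. J. \textbf{62} (2013).

\bibitem[Sch90]{Scholl} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem[Sta]{Stanley} R. P. Stanley, \emph{Combinatorics and commutative algebra}, 2nd ed., Birkh\"auser, 1996.

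\end{thebibliography}

\end{document}
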